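\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\s}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\del}{\partial}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{Im}

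\begin{document}

\title[Symplectic fillings and short characteristic vectors]
{Symplectic fillings, positive scalar curvature and short characteristic vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a $3$--manifold which has positive scalar curvature or is an
L-space. By theorems of Lisca and Ozsv\'ath--Szab\'o, the symplectic
fillings of $Y$ are negative definite. We prove that every minimal
filling $X$ satisfies $b_2(X)\le\frac32\ga(Y)$, where $\ga(Y)$ is
determined by the correction terms of $Y$, and that this is sharp for
every value of $b_2$. We also prove that an arbitrary closed
$3$--manifold smoothly bounds only finitely many definite lattices up to
summands $(\pm1)$, so that a conjecture of Lisca holds without its
curvature and symplectic hypotheses. For this we answer a question of
Elkies: the rank of a definite lattice with no vectors of norm one is
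bounded linearly by the defect of its shortest characteristic vector.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{Known facts and questions on definite fillings}

All manifolds are smooth, compact and oriented. They are connected, but
their boundaries need not be. A \emph{$4$--manifold with contact
boundary} $(X,\xi)$ is a $4$--manifold $X$ with a positive contact
structure $\xi$ on $\del X$, and a symplectic form $\om$ on $X$ is
\emph{compatible} if $\om|_\xi>0$. When $\del X=Y$ is connected we then
call $X$ a \emph{symplectic filling} of $Y$. We say that $X$ is
\emph{minimal} if it contains no smoothly embedded sphere of square $-1$.
For strong fillings this agrees with symplectic minimality
(\cite{LM}, proposition~3.1).

Lisca (\cite{Li}, theorem~1.4) proved that if $(X,\xi)$ has a compatible
symplectic form and some component $Y$ of $\del X$ has a metric of
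positive scalar curvature, then $\del X=Y$ and $b_2^+(X)=0$. Ozsv\'ath
and Szab\'o (\cite{OS2}, theorem~1.4) reached the same conclusion when
$Y$ is an \emph{L-space}, ie a rational homology sphere such that
$\widehat{HF}(Y)$ is free of rank $|H_1(Y;\Z)|$. This paper concerns the
remaining, negative part of the intersection form.

A \emph{lattice} will always be integral and positive definite. We call
it \emph{reduced} if it has no vector with $|x|^2=1$. Each lattice splits
uniquely as $J=\Z^m\oplus\widetilde J$ with $\widetilde J$ reduced. If
$b_2^+(X)=0$, we denote by $J_X$ the quotient of $H_2(X;\Z)$ by the
radical of the intersection form, equipped with \emph{minus} that form.
Lisca conjectured that the symplectic fillings of a rational homology
sphere of positive scalar curvature give only finitely many lattices
$\widetilde J_X$, and he proved that finitely many of them are even
(\cite{Li}, conjecture~1.8 and corollary~1.6). One can ask for more in
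two directions.

\begin{quest}\label{q:sharp}
If $Y$ has positive scalar curvature or is an L-space, what is the best
bound on $b_2$ for its minimal symplectic fillings?
\end{quest}

\begin{quest}\label{q:smooth}
Let $Y$ be any closed $3$--manifold. Do the smooth $4$--manifolds $X$
with $\del X=Y$ and $b_2^+(X)=0$ give only finitely many lattices
$\widetilde J_X$?
\end{quest}

Li and Mak \cite{LM}, extending work of Stipsicz \cite{St}, bounded
$2\chi+3\si$ from below on the minimal strong fillings of a given contact
manifold. In the setting of question~\ref{q:sharp} this bounds $b_2$ in
terms of an auxiliary symplectic cap. Together with the finiteness
theorem for tight contact structures \cite{CGH}, it can be used to deduce
Lisca's conjecture as originally stated. As for question~\ref{q:smooth},
Choe and Park \cite{CP} answered it affirmatively for spherical manifolds
and for rational homology spheres bounding a positive definite manifold.
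Behrens and Golla \cite{BG} proved the finiteness of the even lattices
for every $Y$.

The basic constraint on $J_X$ goes back to Fr\o yshov \cite{Fr1} and
Ozsv\'ath--Szab\'o \cite{OS1}. For a lattice $J$ with dual $J^*$, define
the characteristic vectors and the \emph{defect} by
\begin{gather*}
\Char(J)=\{c\in J^*\mid c\cdot x\equiv|x|^2 \bmod 2
\text{ for all }x\in J\},\\
\df(J)=\rank J-\min\{|c|^2\mid c\in\Char(J)\}.
\end{gather*}
For a closed $3$--manifold $Y$ put
\[
\ga(Y)=\max_{\bt}\ \bigl(4\,\underline d(Y,\bt)+2b_1(Y)\bigr),
\]
where $\bt$ runs over the finitely many torsion $\Spin^c$ structures and
$\underline d$ is the twisted correction term of \cite{BG}. For a
rational homology sphere, $\ga(Y)=4\max_{\bt}d(Y,\bt)$. The constraint
reads $\df(J_X)\le\ga(Y)$ (lemma~\ref{l:defect}).

Elkies \cite{Elk1} showed that $\Z^n$ is the only unimodular lattice of
rank $n$ and defect zero, and Owens and Strle \cite{OwS} extended his
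theorem to other determinants. The defect of a unimodular lattice is a
multiple of $8$. Let $N_k$ be the supremum of the ranks of the reduced
unimodular lattices of defect at most $8k$.

\begin{quest}[Elkies \cite{Elk2}]\label{q:Elkies}
Is $N_k$ finite for every $k$?
\end{quest}

Elkies \cite{Elk2} found that $N_1=23$, and Gaulter \cite{Ga1,Ga2} proved
that $N_2$ and $N_3$ are finite. Nebe and Venkov \cite{NV} obtained the
bound $46$ for $k=2$ when there are no vectors of norm two. To our
knowledge the question was open for all $k\ge4$.

\subsection{Statement of results}

Our main theorem strengthens those of Lisca and Ozsv\'ath--Szab\'o under
the same hypotheses, and answers question~\ref{q:sharp} in terms of
$\ga(Y)$.

\begin{thm}\label{t:main}
Let $(X,\xi)$ be a $4$--manifold with contact boundary and $\om$ a
compatible symplectic form. Assume that a component $Y$ of $\del X$ has a
metric of positive scalar curvature or is an L-space, so that $\del X=Y$
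and $b_2^+(X)=0$. Then
\[
\rank\widetilde J_X\le\tfrac32\,\ga(Y).
\]
If $X$ is minimal, then every non-torsion class $x\in H_2(X;\Z)$
satisfies
\begin{equation}\label{e:adj}
x\cdot x+|\langle c_1(\om),x\rangle|\le-2,
\end{equation}
and
\begin{equation}\label{e:b2}
b_2(X)\le\tfrac32\,\ga(Y).
\end{equation}
For each $n$, equality holds in \eqref{e:b2} for some minimal filling
with $b_2=n$ of a manifold of positive scalar curvature.
\end{thm}

For an L-space, \eqref{e:b2} says that $b_2(X)\le6\max_{\bt}d(Y,\bt)$.
Inequality \eqref{e:adj} has several precursors. The absence of classes
of square $-1$ was proved for minimal fillings of planar contact
structures in \cite{GGP}. For Stein fillings, \eqref{e:adj} is close to
the uniqueness properties of the canonical $\Spin^c$ structure found in
\cite{KM1,Pl}, which were applied to links of singularities in \cite{BP}.

Without a symplectic form \eqref{e:adj} is not available, and we use the
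following result instead.

\begin{thm}\label{t:lattice}
Let $J$ be a reduced lattice of rank $n$ and arbitrary determinant.
\begin{enumerate}
\item We have $n\le8\df(J)$.
\item More precisely, $n\le\frac{49}{16}\df(J)$. If $J$ is
indecomposable, then $n\le3\df(J)+1$ when $J$ is unimodular, and
$n\le3\df(J)$ otherwise.
\end{enumerate}
\end{thm}

The proof of (1) uses only classical tools. The proof of (2) uses a
theorem on theta divisors from a recent preprint of Meng and Popa
\cite{MP}, quoted below as theorem~\ref{t:MP}. The next two corollaries
answer questions~\ref{q:Elkies} and~\ref{q:smooth}.

\begin{cor}\label{c:Elkies}
For every $k\ge1$ we have $23k\le N_k\le\frac{49}2k$.
\end{cor}

\begin{proof}
The upper bound is theorem~\ref{t:lattice}. The shorter Leech lattice is
reduced and unimodular, of rank $23$ and defect $8$ \cite{Elk2}. Since
the defect is additive, the sum of $k$ copies gives the lower bound.
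\end{proof}

\begin{cor}\label{c:smooth}
Let $Y$ be any closed $3$--manifold. Every smooth $4$--manifold $X$ with
$\del X=Y$ and $b_2^+(X)=0$ satisfies
$\rank\widetilde J_X\le\frac{49}{16}\ga(Y)$. The lattices
$\widetilde J_X$ of all such manifolds fall into finitely many
isomorphism classes.
\end{cor}

\begin{proof}
By lemma~\ref{l:defect}, $\df(\widetilde J_X)\le\ga(Y)$ and
$\det\widetilde J_X\le|\Tor H_1(Y;\Z)|$. Theorem~\ref{t:lattice} bounds
the rank, and there are finitely many lattices of given rank and
determinant \cite{MH}.
\end{proof}

\begin{rem}
Theorem~\ref{t:main} does not depend on \cite{MP}. Neither do the answers
to questions~\ref{q:smooth} and~\ref{q:Elkies}, because
theorem~\ref{t:lattice}(1) already gives
$\rank\widetilde J_X\le8\ga(Y)$ and $N_k\le64k$. The best constant in
theorem~\ref{t:lattice} lies between $\frac{46}{16}$ and $\frac{49}{16}$.
We have not determined it, and we do not know whether $N_k=23k$.
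\end{rem}

Section~\ref{s:prelim} collects what we need about correction terms,
Seiberg--Witten invariants and theta series. In section~\ref{s:main} we
first bound the defect of a lattice in terms of the order of vanishing of
a signed theta series. Inequality \eqref{e:adj} forces this order to be
zero, which gives theorem~\ref{t:main}. We then prove
theorem~\ref{t:lattice}(1) by constructing a short characteristic vector
at random. Finally we prove theorem~\ref{t:lattice}(2) by viewing the
order of vanishing as a multiplicity of a theta divisor.

\section{Preliminaries}\label{s:prelim}

\subsection{Correction terms}

The set $\Char(J)$ is a coset of $2J^*$. The defect is additive under
orthogonal sums and vanishes on $\Z$, so $\df(J)=\df(\widetilde J)$. If
$J$ has finite index in a lattice $L$, then $\Char(L)\subset\Char(J)$,
so $\df(L)\le\df(J)$. The following lemma is a reformulation of results
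of \cite{BG}.

\begin{lem}\label{l:defect}
If $\del X=Y$ is connected and $b_2^+(X)=0$, then $\df(J_X)\le\ga(Y)$
and $\det J_X\le|\Tor H_1(Y;\Z)|$.
\end{lem}

\begin{proof}
By \cite{BG}, theorem~1.1, if $\s$ is a $\Spin^c$ structure on $X$ whose
restriction $\bt$ to $Y$ is torsion, then
$c_1(\s)^2+b_2^-(X)\le4\underline d(Y,\bt)+2b_1(Y)$. Since
$H^2(X;\Z)\to\Hom(H_2(X;\Z),\Z)$ is onto, every $c\in\Char(J_X)$ is
induced by some $c_1(\s)$. The image of $H_2(Y;\Z)$ lies in the radical,
so $\s|_Y$ is torsion, and $c_1(\s)^2=-|c|^2$. This gives the first
inequality.

Let $K\subset H^2(X;\Z)$ consist of the classes with torsion restriction
to $Y$. Evaluation maps $K$ onto $J_X^*$. The kernel of
$K\to\Tor H^2(Y;\Z)$ is the image of $H^2(X,Y;\Z)\cong H_2(X;\Z)$, and it
is mapped onto $J_X$. Hence $J_X^*/J_X$ is a subquotient of
$\Tor H^2(Y;\Z)\cong\Tor H_1(Y;\Z)$.
\end{proof}

\subsection{Seiberg--Witten invariants and caps}

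Let $Z$ be a closed $4$--manifold with $b_2^+(Z)>1$. We identify $H_2(Z)$
with $H^2(Z)$. If the moduli space of a $\Spin^c$ structure $\s$ has
dimension $2j\ge0$, then $\SW_Z(\s)$ is obtained by evaluating on it the
$j$th power of the point class $U$. If $Z$ has a symplectic form $\om$,
with canonical $\Spin^c$ structure $\s_\om$, then
$c_1(\s_\om)=c_1(\om)$, and Taubes \cite{Ta1,Ta2,Ta3} proved the
following.
\begin{enumerate}
\item[(T1)] The moduli space of $\s_\om$ has dimension zero, and
$\SW_Z(\s_\om)=\pm1$.
\item[(T2)] If $\SW_Z(\s)\ne0$, then
$(c_1(\s)-c_1(\om))\cdot[\om]\ge0$.
\item[(T3)] If $x\neq0$ and $\SW_Z(\s_\om+x)\ne0$, then for any
compatible almost complex structure $x$ is a sum, with positive
multiplicities, of classes of irreducible pseudo-holomorphic curves.
\end{enumerate}

The next lemma is a form of the generalized blow-up formula (see
\cite{Mi}, theorem~1, and \cite{Fr2}). We recall the argument.

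\begin{lem}\label{l:glue}
Let $Z=X_0\cup_{Y_0}C$ be closed, where $Y_0$ is an L-space,
$b_1(X_0)=b_2^+(X_0)=0$ and $b_2^+(C)>1$. Let $\s,\s'$ be $\Spin^c$
structures on $Z$ which agree on $C$. If the moduli space of $\s$ has
dimension zero and $c_1(\s')^2\ge c_1(\s)^2$, then
$\SW_Z(\s')\equiv\SW_Z(\s)\bmod2$.
\end{lem}

\begin{proof}
Write $c_1(\s')^2-c_1(\s)^2=8j$ and $\bt=\s|_{Y_0}$. We use monopole
Floer homology over $\F_2$. Let
$\phi,\phi'\in\widehat{HM}_\bullet(Y_0,\bt)$ be the relative invariants
of $X_0$ for $\s$ and $\s'$. As $b_1(Y_0)=0$ and $b_2^+(C)>1$, the
composition law (\cite{KM2}, sections 3.5, 3.6 and 27) gives a linear
functional $\lambda$, depending only on $(C,\s|_C)$, with
$\SW_Z(\s)=\lambda(\phi)$ and $\SW_Z(\s')=\lambda(U^j\phi')$ modulo $2$.

Since $b_1(X_0)=b_2^+(X_0)=0$, the images of $\phi$ and $\phi'$ in
$\overline{HM}_\bullet(Y_0,\bt)\cong\F_2[U^{-1},U]]$ are non-zero
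(\cite{KM2}, section~39.1). They are homogeneous, and the degree of
$\phi'$ exceeds that of $\phi$ by $2j$. The reduced monopole Floer
homology of an L-space vanishes \cite{KLT}, so
$\widehat{HM}_\bullet\to\overline{HM}_\bullet$ is injective. Therefore
$\phi=U^j\phi'$.
\end{proof}

A filling $(X,\om)$ of $(Y,\xi)$ is \emph{strong} if $\om=d\alpha$ near
$Y$, with $\alpha|_Y$ a positive contact form for $\xi$. Let $(P,\om_P)$
be a strong concave filling (a \emph{cap}) of $(Y,\xi)$, with
corresponding primitive $\alpha_P$ near $\del P$. For small $t>0$ one can
join $(X,t\om)$ to $(P,\om_P)$ by a piece of the symplectization of $Y$.
This gives a smooth family of symplectic forms $\om_t$ on $Z=X\cup_YP$.
By Stokes' theorem,
\begin{equation}\label{e:class}
[\om_t]=\Omega_P+t\,\Omega_X,
\end{equation}
where $\Omega_P,\Omega_X\in H^2(Z;\R)$ are the images of the relative
classes $[(\om_P,\alpha_P)]$ and $[(\om,\alpha)]$. An \emph{exceptional
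sphere} is an embedded symplectic sphere of square $-1$.

\begin{lem}[\cite{LMY}, corollary~2.12; \cite{LM}, lemma~3.2]\label{l:LMY}
If $X$ contains no exceptional sphere, then the class $E$ of any
exceptional sphere in $(Z,\om_t)$ satisfies $\Omega_P\cdot E>0$.
\end{lem}

\subsection{Theta series}

Let $J$ be a lattice of rank $n\geq1$ and determinant $\de$, and put
$V=J\otimes\R$. Extend the inner product bilinearly to $V_\C$. For
$a,b\in V$, $z\in V_\C$ and $\tau$ in the upper half plane, set
\[
\vartheta[a,b](\tau,z)=\sum_{v\in J+a}
e^{\pi i\tau|v|^2+2\pi i\,v\cdot(z+b)}.
\]
Poisson summation gives
\begin{equation}\label{e:Poisson}
\vartheta[a,b]\Bigl(-\frac1\tau,\frac z\tau\Bigr)=
\frac{(\tau/i)^{n/2}}{\sqrt\de}\,e^{\pi i\,z\cdot z/\tau+2\pi i\,a\cdot b}
\sum_{v\in J^*+b}e^{\pi i\tau|v|^2+2\pi i\,v\cdot(z-a)}.
\end{equation}
We shall use the valence formula in the following standard form.

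\begin{lem}\label{l:valence}
Let $f\not\equiv0$ be a holomorphic map from the upper half plane to a
finite-dimensional hermitian space. Suppose that
$\|f(\tau+1)\|=\|f(\tau)\|$ and $\|f(-1/\tau)\|=|\tau|^w\|f(\tau)\|$. If
$\|f(\tau)\|=O(e^{-\pi\kappa\im\tau})$ as $\im\tau\to\infty$, then
$\kappa\le w/6$.
\end{lem}

\begin{proof}
Dedekind's function $\eta$ has no zeros. The function $|\eta|^{2w}$
transforms like $\|f\|$ and is asymptotic to $e^{-\pi w\im\tau/6}$. So
$\|f/\eta^{2w}\|$ is subharmonic and $SL_2(\Z)$--invariant. If
$\kappa>w/6$ it tends to zero at the cusp, and hence attains its maximum.
It is then constant, and therefore zero, which is a contradiction.
\end{proof}

The last result of this section is needed only for
theorem~\ref{t:lattice}(2).

\begin{thm}[Meng--Popa \cite{MP}]\label{t:MP}
Let $(A,\Theta)$ be a complex principally polarized abelian variety of
dimension $g$. If $\Theta$ is irreducible, then each of its points has
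multiplicity at most $(g+1)/2$.
\end{thm}

\section{Proofs of the main results}\label{s:main}

\subsection{The defect and an order of vanishing}

For $c\in\Char(J)$ consider the signed theta series
\[
\theta_c(\tau,z)=\sum_{x\in J}(-1)^{|x|^2}
e^{\pi i\tau|x+c/2|^2+2\pi i(x+c/2)\cdot z}
=e^{-\pi i|c|^2/2}\,\vartheta[\tfrac c2,\tfrac c2](\tau,z).
\]
Up to sign it depends only on $c$ modulo $2J$, and it is not identically
zero. Let $m(J)$ be the least $m\ge0$ such that, for some $c$ and some
$\tau$, the Taylor series of $\theta_c(\tau,\cdot)$ at $z=0$ has a
non-zero term of degree $m$.

\begin{prop}\label{p:order}
Every lattice $J$ of rank $n$ satisfies $\df(J)\ge\frac23(n-m(J))$.
\end{prop}

\begin{proof}
Let $c,c'$ run over representatives of the $\de$ classes in
$\Char(J)/2J$. Since $|x+c/2|^2-|c/2|^2$ is even for $x\in J$,
\[
\theta_c(\tau+1,z)=e^{\pi i|c|^2/4}\,\theta_c(\tau,z).
\]
The set $J^*+c/2=\frac12\Char(J)$ is the disjoint union of the cosets
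$J+c'/2$. For $v=x+c'/2$ we have
$e^{-\pi i\,v\cdot c}=(-1)^{|x|^2}e^{-\pi i\,c\cdot c'/2}$. So
\eqref{e:Poisson} becomes
\[
\theta_c\Bigl(-\frac1\tau,\frac z\tau\Bigr)
=(\tau/i)^{n/2}e^{\pi i\,z\cdot z/\tau}\sum_{c'}S_{cc'}\,
\theta_{c'}(\tau,z),\qquad
S_{cc'}=\frac{e^{-\pi i\,c\cdot c'/2}}{\sqrt\de}.
\]
The matrix $S$ is unitary, by the orthogonality of the characters of
$J^*/J$.

Put $m=m(J)$. Let $f(\tau)$ be the vector whose $c$--th entry is the
homogeneous part of degree $m$ of $\theta_c(\tau,\cdot)$, and fix a
hermitian norm on the polynomials of degree $m$. All terms of lower
degree vanish, so comparing the terms of degree $m$ gives
$f(-1/\tau)=\tau^m(\tau/i)^{n/2}Sf(\tau)$. Thus lemma~\ref{l:valence}
applies to $f$, with $w=n/2+m$ and $\kappa=\frac14\min_{\Char(J)}|c|^2$.
It yields $\min|c|^2\le(n+2m)/3$, which is the assertion.
\end{proof}

\begin{cor}\label{c:unique}
Suppose that some $c\in\Char(J)$ satisfies $|c\cdot x|<|x|^2$ for all
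non-zero $x\in J$. Then $\rank J\le\frac32\df(J)$.
\end{cor}

\begin{proof}
For $x\ne0$ we have $|x+c/2|^2>|c/2|^2$. Hence the term $x=0$ dominates
$\theta_c(\tau,0)$ as $\im\tau\to\infty$, and $m(J)=0$.
\end{proof}

\subsection{Symplectic fillings}

\begin{prop}\label{p:adj}
Let $Y$ have positive scalar curvature or be an L-space. Let $(X,\om)$ be
a strong filling of $Y$ containing no exceptional sphere. If
$x\in H_2(X;\Z)$ and $x\cdot x<0$, then
$x\cdot x+\langle c_1(\om),x\rangle<0$.
\end{prop}

\begin{proof}
We first enlarge $X$ to a strong filling $X_0=X\cup W$ of an L-space
$Y_0$. If $Y$ is an L-space, let $W$ be a collar. If $Y$ has positive
scalar curvature, then by Perelman's work \cite{Pe} it is diffeomorphic
to $Y_0\#k(S^1\times S^2)$, where $Y_0$ is a connected sum of spherical
space forms and hence an L-space. In this case let $W$ consist of
Weinstein $2$--handles \cite{We} attached along Legendrian
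representatives of the $k$ circles $S^1\times\{\mathrm{pt}\}$. The new
boundary is $Y_0$, whatever the framings are.

By \cite{OS2}, theorem~1.4, $b_2^+(X_0)=0$. Moreover $b_1(X_0)=0$.
Indeed, a surjection $H_1(X_0;\Z)\to\Z$ would vanish on the finite group
$H_1(Y_0;\Z)$. Its reduction modulo $2$ would define a connected double
cover of $X_0$ with boundary $Y_0\sqcup Y_0$ and a compatible symplectic
form, which the same theorem forbids.

Choose a cap $C$ of $Y_0$ with $b_2^+(C)>1$ \cite{EH}. Then $P=W\cup C$
is a cap of $Y$, and $Z=X\cup P=X_0\cup C$ carries the symplectic forms
$\om_t$ of \eqref{e:class}. They share a canonical $\Spin^c$ structure
$\s$, whose Chern class $c_1$ restricts to $c_1(\om)$ on $X$.

Suppose that $x\cdot x+c_1\cdot x\ge0$. The structure $\s'=\s+x$ agrees
with $\s$ on $C$, and
\[
c_1(\s')^2-c_1^2=4(x\cdot x+c_1\cdot x)\ge0.
\]
By (T1) and lemma~\ref{l:glue}, $\SW_Z(\s')\ne0$. Fix one of the forms
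$\om_t$ and a generic compatible almost complex structure. By (T3), $x$
is a positive combination of classes of distinct irreducible curves.
Since $x\cdot x<0$, one of these classes, say $E$, has $x\cdot E=-p$ with
$p\ge1$. Positivity of intersections forces $E\cdot E<0$. If the
normalization of this curve has genus $g$, genericity gives
$c_1\cdot E+g-1\ge0$. The adjunction inequality then gives
\[
E\cdot E\ge c_1\cdot E+2g-2\ge g-1 .
\]
Hence $g=0$ and equality holds throughout. So the curve is an exceptional
sphere, and $c_1\cdot E=1$.

The reflection $a\mapsto a+2(a\cdot E)E$ is induced by an
orientation-preserving diffeomorphism of $Z$. It sends
$c_1(\s')=c_1+2x$ to $c_1+2(x-(2p-1)E)$. The latter is therefore the
Chern class of a $\Spin^c$ structure with non-zero invariant. Applying
(T2) to each of the forms $\om_t$, we get
\[
(2p-1)\,[\om_t]\cdot E\le[\om_t]\cdot x=t\,\langle[\om],x\rangle
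\]
for all small $t>0$. Letting $t\to0$ and using \eqref{e:class} gives
$\Omega_P\cdot E\le0$. This contradicts lemma~\ref{l:LMY}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:main}]
We know from \cite{Li,OS2} that $\del X=Y$ and $b_2^+(X)=0$. The
restriction map $H^2(X;\R)\to H^2(Y;\R)$ is zero. This is clear for an
L-space, and in the case of positive scalar curvature it follows from
\cite{Li}, proposition~2.1, and the non-vanishing theorem of \cite{KM1}.
Hence the intersection form of $X$ is negative definite, and $\om$ is
exact near $Y$. By \cite{El}, proposition~4.1, we can modify $\om$ in a
collar, without changing $c_1(\om)$, so that the filling becomes strong.

Suppose first that $X$ contains no exceptional sphere, as is the case if
$X$ is minimal. Apply proposition~\ref{p:adj} to $\pm x$. Since
$x\cdot x\pm\langle c_1(\om),x\rangle$ is even, we obtain \eqref{e:adj}.
In particular $J_X$ is reduced, and $c_1(\om)$ defines a characteristic
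vector as in corollary~\ref{c:unique}. By that corollary and
lemma~\ref{l:defect},
\[
b_2(X)=\rank J_X\le\tfrac32\df(J_X)\le\tfrac32\,\ga(Y).
\]
In general, finitely many blow-downs turn $X$ into a strong filling $X'$
with no exceptional sphere. Then $J_X=\Z^m\oplus J_{X'}$ with $J_{X'}$
reduced, so $\rank\widetilde J_X=b_2(X')\le\frac32\ga(Y)$.

Finally, let $X_n$ be the boundary connected sum of $n$ copies of the
disk bundle over $S^2$ with Euler number $-3$. It is a Stein domain, and
it is minimal because it has no class of square $-1$. Its boundary $Y_n$
is a connected sum of lens spaces, so it has positive scalar curvature.
The correction terms of $Y_1$ are $\frac16,\frac16,-\frac12$, and
correction terms are additive \cite{OS1}. Thus $\ga(Y_n)=2n/3$, while
$b_2(X_n)=n$.
\end{proof}

\subsection{Random characteristic vectors}

We pass from general lattices to unimodular ones by gluing copies of a
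lattice along a quaternion matrix, as in \cite{OwS}. The last property in
the next lemma will be needed only in subsection~\ref{ss:mult}.

\begin{lem}\label{l:over}
For every lattice $J$ and every $R>0$ there are an integer $N\geq1$ and a
unimodular lattice $L$ with $J^N\subset L\subset(J^*)^N$, such that each
vector of $L\setminus J^N$ has at least $R$ of its $N$ components outside
$J$.
\end{lem}

\begin{proof}
Let $\de=\det J$. By Legendre's three-square theorem we can write
$4\de-2=a_1^2+a_2^2+a_3^2$. Let $M_0$ be the $4\times4$ matrix of
multiplication by the quaternion with coordinates $(1,a_1,a_2,a_3)$, so
that $M_0^TM_0=(4\de-1)\mathrm{Id}$. For odd $j$ let $M=M_0^{\otimes j}$,
a matrix of size $s=4^j$. Then $M^TM\equiv-\mathrm{Id}\bmod\de$. Put
$N=2s$ and
\[
L=\{(x,y)\in(J^*)^s\oplus(J^*)^s\mid y-Mx\in J^s\}.
\]
Inner products in $J^*$ lie in $\frac1\de\Z$, so $L$ is integral. It
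contains $J^N$ with index $\de^s$, so it is unimodular.

Let $p$ be a prime dividing $\de$. Write $\wt$ for the number of non-zero
entries of a vector over $\F_p$. For an invertible matrix $A$ over $\F_p$
let $\mu(A)=\min_{v\ne0}\wt(v)\wt(Av)$. The matrix $M_0$ is invertible
modulo $p$. Since $p^2$ does not divide $4\de-2$, each of its columns has
at least two non-zero entries modulo $p$. So $\mu(M_0)\ge2$.

Next, $\mu(A\otimes B)\ge\mu(A)\mu(B)$. To see this, regard $v\neq0$ as a
matrix, so that $(A\otimes B)v=AvB^T$, and let $vB^T$ have $r_1$ non-zero
rows and $r_2$ non-zero columns. Each of the $r_1$ non-zero rows of $v$
has weight at least $\mu(B)/r_2$. Each of the $r_2$ non-zero columns of
$AvB^T$ has weight at least $\mu(A)/r_1$. Multiplying the two resulting
estimates proves the inequality. Consequently
$\wt(v)+\wt(Mv)\ge2^{j/2}$ for every non-zero $v\in\F_p^s$.

A vector of $L\setminus J^N$ has non-zero image in $(J^*/J)^N$, and some
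multiple of that image has prime order $p\mid\de$. Apply a suitable
linear functional on the $p$--torsion subgroup of $J^*/J$ to each
component of this multiple. The result is a non-zero vector of the form
$(v,Mv)\in\F_p^N$. Hence the original vector has at least $2^{j/2}$
components outside $J$, and it suffices to take $j$ large.
\end{proof}

Let $I(J)$ be the mean, over the torus $V/J^*$, of the squared distance
to $J^*$. For example, $I(\Z^n)=n/12$. The next proposition was suggested
by the formula of de Jong and Shokrieh \cite{dJS}, which relates such
second moments to heights of theta divisors. We give a direct proof.

\begin{prop}\label{p:moment}
Every lattice $J$ of rank $n$ satisfies $I(J)\le n/12$.
\end{prop}

\begin{proof}
If $L\subset(J^*)^N$ is as in lemma~\ref{l:over}, then
$N\,I(J)=I(J^N)\le I(L)$. So we may assume that $J$ is unimodular. Let
$\psi$ be the squared distance to $J$. Fix $c\in\Char(J)$, and put
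$h=c/2$ and
\[
f_{a,b}(\tau)=\vartheta[a+h,b+h](\tau,0).
\]
The modulus $|f_{a,b}|$ depends only on the class of $(a,b)$ in
$(V/J)^2$. Using $e^{\pi i|x|^2+2\pi i\,x\cdot h}=1$ for $x\in J$,
formula \eqref{e:Poisson}, and $2h\in J$, we find
\[
|f_{a,b}(\tau+1)|=|f_{a,a+b}(\tau)|,\qquad
|f_{a,b}(-1/\tau)|=|\tau|^{n/2}\,|f_{b,-a}(\tau)|.
\]
Also $|f_{a,b}(\tau)|=O(e^{-\pi\psi(a+h)\im\tau})$.

Let $T_\ell$ be the group of $\ell$--torsion points of $(V/J)^2$, and let
$T'_\ell\subset T_\ell$ consist of those with $f_{a,b}\not\equiv0$. The
two substitutions above permute $T'_\ell$. Applying
lemma~\ref{l:valence} to the product of the $f_{a,b}$ over $T'_\ell$,
with $w=n|T'_\ell|/2$, we obtain
\begin{equation}\label{e:avg}
\sum_{(a,b)\in T'_\ell}\psi(a+h)\le\frac n{12}\,|T'_\ell|.
\end{equation}
The function $(a,b)\mapsto f_{a,b}(i)$ is real analytic on $V^2$ and is
positive at $(-h,-h)$. Its zeros therefore form a closed null set in
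$(V/J)^2$. The sets $T_\ell$ become equidistributed as $\ell\to\infty$,
so $|T'_\ell|/|T_\ell|\to1$. Since $\psi$ is continuous and bounded,
dividing \eqref{e:avg} by $|T_\ell|$ and passing to the limit gives
$I(J)\le n/12$.
\end{proof}

Magazinov \cite{Ma} proved that the squared covering radius of $J^*$ is
at most $3I(J)$. With proposition~\ref{p:moment}, this gives only
$\df(J)\ge0$. The following variant of his inequality detects the absence
of vectors of norm one.

\begin{proof}[Proof of theorem~\ref{t:lattice}(1)]
Let $T=V/J^*$, with its Haar probability measure. For $u\in T$ let
$r(u)\in V$ be a shortest representative of $u$; it is unique for almost
every $u$. The characters of $T$ are indexed by $J$, so in $L^2$ we can
write
\[
r(u)=\sum_{y\in J}\hat r(y)\,e^{2\pi i\,y\cdot u},\qquad
\sum_{y\in J}|\hat r(y)|^2=I(J)=:I .
\]
Let $I_{\rm odd}$ be the part of the last sum in which $|y|^2$ is odd.
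Fix $c\in\Char(J)$ and put $h=c/2$, so that
$e^{2\pi i\,y\cdot h}=(-1)^{|y|^2}$.

The vector $r(u)+r(u+h)$ represents $2u+h$, and $u\mapsto2u+h$ preserves
the measure. Therefore
\[
4(I-I_{\rm odd})=\int_T|r(u)+r(u+h)|^2\,du\ge\int_T|r(2u+h)|^2\,du=I .
\]
Together with proposition~\ref{p:moment}, this gives $I\le n/12$ and
$I_{\rm odd}\le n/16$.

Now let $u\in T$ be uniformly distributed, and let $g\in V$ be an
independent centered Gaussian vector with covariance
$\si^2\,\mathrm{Id}$. The vector
\[
v=r(u+h+g)-r(u)-g
\]
lies in $h+J^*$, so $2v\in\Char(J)$. For each fixed $g$, the difference
$r(u+h+g)-r(u)$ has mean zero. By Parseval's identity,
\[
\mathbb E|v|^2=n\si^2+2\sum_{y\in J}|\hat r(y)|^2
\Bigl(1-(-1)^{|y|^2}e^{-2\pi^2\si^2|y|^2}\Bigr).
\]
Because $J$ is reduced, every vector of odd norm has $|y|^2\ge3$. Hence
\[
\mathbb E|v|^2\le n\si^2+2I+2e^{-6\pi^2\si^2}I_{\rm odd}
\le n\Bigl(\si^2+\frac16+\frac18e^{-6\pi^2\si^2}\Bigr).
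\]
Take $\si^2=1/30$. Since $\pi^2/5>\log7$, the right hand side is at most
$n(\frac15+\frac1{56})=\frac{61}{280}n$. So some characteristic vector
$2v$ has $|2v|^2\le\frac{61}{70}n$, and
$\df(J)\ge\frac9{70}n\ge\frac18n$.
\end{proof}

\subsection{Multiplicities of theta divisors}\label{ss:mult}

\begin{lem}\label{l:unimod}
An indecomposable unimodular lattice $L$ of rank $n$ satisfies
$n\le3\df(L)+1$.
\end{lem}

\begin{proof}
Choose $\tau$ not imaginary quadratic, and let
$A=(L\otimes\C)/(L+\tau L)$. Since $L$ is unimodular, the hermitian form
$z\cdot\overline{z'}/\im\tau$ is a principal polarization of $A$. Up to a
nowhere vanishing factor, $\theta_c(\tau,\cdot)$ is a translate of
Riemann's theta function. So its zero divisor is a theta divisor
$\Theta\subset A$, and $\Theta$ has multiplicity at least $m(L)$ at the
origin.

If $\Theta$ were reducible, $A$ would be a non-trivial product of
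principally polarized abelian varieties (\cite{BL}, theorem~4.3.1). Now
$A$ is a power of an elliptic curve without complex multiplication, so
$\End(A)=\End_\Z(L)$. The projection onto a factor would then be a
non-trivial idempotent endomorphism of $L$ with orthogonal kernel and
image, and $L$ would be decomposable. Hence $\Theta$ is irreducible, and
theorem~\ref{t:MP} gives $m(L)\le(n+1)/2$. By
proposition~\ref{p:order}, $\df(L)\ge(n-1)/3$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:lattice}(2)]
Lemma~\ref{l:unimod} covers the indecomposable unimodular case. Suppose
next that $J$ is indecomposable of determinant $\de>1$. Choose $\rho$ so
that $J$ is generated by vectors with $|x|^2\le\rho$. Let $R>\de\rho$,
and take $J^N\subset L$ as in lemma~\ref{l:over}. Non-zero vectors of
$J^*$ have $|x|^2\ge1/\de$, so every vector of $L$ with $|x|^2\le\rho$
lies in $J^N$.

Write $L=L_1\oplus\dots\oplus L_q$ with each $L_i$ indecomposable. The
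orthogonal projections onto the $L_i$ preserve $L$ and do not increase
norms. They therefore map the short generators of $J^N$ into $J^N$, and
so $J^N=\bigoplus_i(J^N\cap L_i)$. By Eichler's theorem on the uniqueness
of the decomposition into indecomposable sublattices (\cite{MH},
chapter~II, \S6), each $J^N\cap L_i$ is the sum of some of the $N$ copies
of $J$. It has finite index in $L_i$, and it differs from $L_i$ because
it is not unimodular. Thus $L_i$ contains a vector outside $J^N$, and
$J^N\cap L_i$ must involve at least $R$ copies of $J$. It follows that
$q\le N/R$. By lemma~\ref{l:unimod},
\[
Nn\le3\df(L)+q\le3N\df(J)+N/R .
\]
Dividing by $N$ and letting $R\to\infty$ gives $n\le3\df(J)$.

It remains to prove $n\le\frac{49}{16}\df(J)$ for every reduced $J$. Both
sides are additive, so we may assume that $J$ is indecomposable, and by
the above that it is unimodular. Write $\df(J)=8k$. By part (1), $k\ge1$.
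If $k=1$ then $n\le23$ by \cite{Elk2}. If $k\ge2$ then
$n\le24k+1\le\frac{49}2k$. In both cases $n\le\frac{49}{16}\df(J)$.
\end{proof}

\end{document}
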